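\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\ET}{\mathbb E_{\mathcal T}}
\newcommand{\h}{\mathfrak h^t}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Exact upper tail asymptotics of line ensembles]{Exact upper tail asymptotics of line ensembles\\ via a classification of stationary Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

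\begin{abstract}
Ganguly and Hegde showed that the one-point upper tail and density of a stationary Gibbsian line ensemble are $\exp(-\frac43\theta^{3/2}+O(\theta^{3/4}))$, assuming two correlation inequalities, a monotonicity property, and a priori tail bounds. We determine both quantities up to a factor $1+o(1)$, under weaker hypotheses. At positive temperature the answer contains a Gamma function, which contributes a term of order $\theta^{1/2}\log\theta$ to the exponent. The main step is a classification theorem: a line ensemble with the $H_t$-Brownian Gibbs property whose first curve is stationary about a parabola is the KPZ line ensemble plus an independent random constant. This proves the stationary case of a conjecture of Dauvergne and Syed, and we also obtain that the KPZ line ensemble is an extremal Gibbs measure. The proof rests on a coupling under which the mean discrepancy between the exponentiated gaps of two ensembles is convex in the curve index.
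\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction, results, and proof ideas}

Many height functions in the Kardar--Parisi--Zhang (KPZ) class appear as the first curve of a line ensemble, an infinite family of random curves with a Gibbs resampling property. Ganguly and Hegde \cite{GH} used this structure to study upper tails axiomatically. For every ensemble $\cL$ satisfying four assumptions, they proved that, for large $\theta$,
\begin{equation}\label{e.GH}
\exp\Bigl(-\tfrac43\theta^{3/2}-C\theta^{1/2}\log\theta\Bigr)\le \P\bigl(\cL_1(0)\ge\theta\bigr)\le\exp\Bigl(-\tfrac43\theta^{3/2}+C\theta^{3/4}\Bigr),
\end{equation}
and that the density of $\cL_1(0)$ is $\exp(-\frac43\theta^{3/2}+O(\theta^{3/4}))$.

Two questions remain after \eqref{e.GH}: what the lower order terms are, and which of the assumptions are needed. We find the tail and the density up to a factor $1+o(1)$. We do this by showing that the first assumption of \cite{GH} already determines the ensemble up to an independent vertical shift. The only job left for the other assumptions is to control the upper tail of that shift.

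\subsection{The KPZ and parabolic Airy line ensembles}

A line ensemble is a sequence $\cL=(\cL_1,\cL_2,\ldots)$ of random continuous functions on $\R$. For $0<t<\infty$ let $H_t(x)=2t^{2/3}\exp(t^{1/3}x)$. The ensemble has the \emph{$H_t$-Brownian Gibbs property} if the following holds for all $j\le k$ and $a<b$. Given everything else, the curves $\cL_j,\ldots,\cL_k$ on $(a,b)$ are independent rate two Brownian bridges with the given endpoints, reweighted in proportion to
\[
\exp\Bigl(-\sum_{i=j-1}^k\int_a^b H_t\bigl(\cL_{i+1}(x)-\cL_i(x)\bigr)\dif x\Bigr),\qquad \cL_0\equiv\infty.
\]
For $t=\infty$ (zero temperature), the reweighting is replaced by conditioning on non-intersection.

The basic example for $t<\infty$ is the KPZ line ensemble $\h$ \cite{CH16,Nica}. We normalize it by
\[
\h_1(x)=t^{-1/3}\bigl(\log Z(2t,2t^{2/3}x)+t/12\bigr),
\]
where $Z$ solves the stochastic heat equation $\partial_sZ=\frac12\partial_x^2Z+Z\dot W$ with $Z(0,\cdot)=\delta_0$ and $\dot W$ is space-time white noise. We write $\mathfrak h^\infty$ for the parabolic Airy line ensemble \cite{CH14}. For every $t$, the process $\h_1(x)+x^2$ is stationary and ergodic; see \cite{ACQ,CKNP} for $t<\infty$, and \cite{CS}, which treats all the curves jointly, for $t=\infty$.

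\subsection{Assumptions on the line ensembles}

Our standing hypothesis is the first assumption of \cite{GH}.

\begin{enumerate}
\item[(i)] \textbf{Stationarity and Brownian Gibbs.} There is $t\in(0,\infty]$ such that $\cL$ is $H_t$-Brownian Gibbs, and the law of $x\mapsto\cL_1(x)+x^2$ is translation invariant.
\end{enumerate}

The other assumptions there are (ii)(a), the FKG inequality; (ii)(b), a van den Berg--Kesten (BK) inequality, or a weak form (ii)(b$'$) of it; (iii), monotonicity in conditioning; and (iv), a priori tail bounds. We never use (ii)(a), (iii) or (iv). To compare our results with \eqref{e.GH}, we isolate the following condition.

\begin{enumerate}
\item[(BK)] There are $C$ and $\theta_0$ such that, for all $\theta>\theta_0$ and $x\in\R$,
\[
\P\bigl(\cL_2(x)+x^2>(\log\theta)^C\ \big|\ \cL_1(0)\ge\theta\bigr)\le\tfrac12 .
\]
\end{enumerate}

Given (i), this is immediate from (ii)(b). It also follows from (ii)(b$'$), on taking $x_0=0$, $M=\theta$ and $I=[x,x+1]$ there.

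\subsection{Main results on tail asymptotics}

Define, with $t^{-1/3}=0$ when $t=\infty$,
\[
\Pi_t(\theta)=\frac{\Gamma(1+2t^{-1/3}\theta^{1/2})}{16\pi\theta^{3/2}}\exp\Bigl(-\frac43\theta^{3/2}\Bigr).
\]
The \emph{level} of an ensemble satisfying (i) is the random variable
\begin{equation}\label{e.level}
\xi=\lim_{R\to\infty}\frac1R\int_0^R\bigl(\cL_1(x)+x^2\bigr)\dif x-\E[\h_1(0)].
\end{equation}
The limit exists and is finite almost surely, by Theorem~\ref{t.class} below.

\begin{maintheorem}[One-point tail and density asymptotics]\label{t.tail}
Let $\cL$ satisfy {\rm(i)}, and suppose that
\begin{equation}\label{e.cubic}
r^{-3}\log\P(\xi>r)\to-\infty\quad\text{as }r\to\infty .
\end{equation}
Then, as $\theta\to\infty$,
\begin{align*}
\P\bigl(\cL_1(0)\ge\theta\bigr)&=\Pi_t(\theta)\,\E\bigl[e^{2\theta^{1/2}\xi}\bigr]\,(1+o(1)),\\
\frac1{\mathrm d\theta}\P\bigl(\cL_1(0)\in[\theta,\theta+\mathrm d\theta]\bigr)&=2\theta^{1/2}\,\Pi_t(\theta)\,\E\bigl[e^{2\theta^{1/2}\xi}\bigr]\,(1+o(1)).
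\end{align*}
Condition \eqref{e.cubic} holds automatically in each of the following cases.
\begin{enumerate}
\item[(a)] The process $\cL_1(x)+x^2$ is ergodic, or the law of $\cL$ is an extremal Gibbs measure. Then $\xi$ is constant and both $o(1)$ terms are $O(\theta^{-1/2}\log^2\theta)$. For $\cL=\h$ we have $\xi=0$, and this bound is uniform over $t\in[t_0,\infty]$ for each $t_0>0$.
\item[(b)] $\cL$ satisfies {\rm(BK)}. Then both $o(1)$ terms are $O(\theta^{-1/2}(\log\theta)^{C})$, and $|\log\E[e^{2\theta^{1/2}\xi}]|\le\theta^{1/2}(\log\theta)^C$, for some $C$ and all large $\theta$.
\end{enumerate}
\end{maintheorem}

Case (b) contains every ensemble covered by Theorems 1 and 2 of \cite{GH}. In case (a) with $t<\infty$, Stirling's formula gives
\[
\log\P\bigl(\cL_1(0)\ge\theta\bigr)=-\tfrac43\theta^{3/2}+t^{-1/3}\theta^{1/2}\log\theta+O(\theta^{1/2}).
\]

\begin{remark}
The exponent $3$ in \eqref{e.cubic} is the natural threshold. Let $\cL=\h+\xi$ with $\xi$ independent and $\P(\xi>r)=\exp(-r^b)$ for some $0<b<3$. Then (i) holds. However, restricting to $\{\xi>\theta^{1/4+\eps}\}$ with $\eps$ small shows that even the upper bound in \eqref{e.GH} fails.
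\end{remark}

\subsection{Main results on stationary and extremal ensembles}

Theorem~\ref{t.tail} is derived from the following result, which needs no moment or tail hypothesis.

\begin{maintheorem}[Classification of stationary ensembles]\label{t.class}
Let $\cL$ satisfy {\rm(i)}. Then the limit \eqref{e.level} exists almost surely, and $\cL-\xi$ has the law of $\h$ and is independent of $\xi$.
\end{maintheorem}

For $t=\infty$ this is due to Aggarwal and Huang \cite{AH}; our contribution is the case $t<\infty$. It follows that every result known for $\h$, including the two-point estimates and limit shapes of \cite{GH}, holds for $\cL-\xi$ under (i) alone.

\begin{maintheorem}[Extremality of the KPZ line ensemble]\label{t.extremal}
Let $t<\infty$. The tail $\sigma$-algebra of $\h$ is trivial, and $(\h_k(x)+x^2)_{k\ge1}$ is mixing under translations. The extremal Gibbs measures that satisfy {\rm(i)} are exactly the laws of $\h+c$, $c\in\R$.
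\end{maintheorem}

The triviality of the tail was raised as an open question in \cite[Appendix A.4]{GH}.

\subsection{Predictions and previous work}

At $t=\infty$, $\Pi_t$ is the classical Tracy--Widom tail. For the KPZ equation, Corwin and Ghosal \cite{CG} obtained the exponent $3/2$ uniformly in time, and Das and Tsai \cite{DT} obtained the coefficient $4/3$ in the large deviation limit. The bound \eqref{e.GH} for $\h$ combines \cite{GH} with the BK inequality of \cite{GHZ25}, and ratios of nearby tail probabilities were estimated in \cite{GHZ23}. The Gamma function prefactor was predicted by Le Doussal, Majumdar and Schehr \cite{LMS} in the regime $\theta\asymp t^{2/3}\to\infty$. For $\h$ itself, we deduce it rather quickly from the exact formula of \cite{ACQ}, in the form given in \cite{BG,GS}. So, unlike \cite{GH}, we do use integrability, though only that of $\h$. Most of the work lies in showing that there are no other ensembles to consider.

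On the classification side, Aggarwal and Huang \cite{AH} characterized the Airy line ensemble by its Gibbs property and the approximately parabolic shape of its first curve. This confirmed a prediction of Okounkov and Sheffield recorded in \cite{CH14}. At positive temperature, Dimitrov \cite{Dim} showed that the full law of the first curve determines the ensemble. Dauvergne and Syed \cite{DS} recently located the deep curves of $\h$ and conjectured the positive temperature analogue of the theorem of \cite{AH} (their Conjecture 1.8). Theorem~\ref{t.class} proves that conjecture when the first curve is stationary about the parabola. We do not treat the non-stationary case.

\subsection{Proof outline}

We rescale so that the interaction is $e^x$ and the parabola is $-\kappa x^2/2$. Let $F_k$ be the exponential of the difference between curves $k+1$ and $k$. This is the force that holds up the first $k$ curves, and stationarity forces $\E F_k=\kappa k$.

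\subsubsection*{Convexity in the index}
We couple the given ensemble with a KPZ line ensemble of curvature $\alpha$, whose forces are $\tilde F_k$, by running two Langevin dynamics with the same noise. This is the coupling used by Funaki and Spohn \cite{FS} for gradient Gibbs measures. Their argument uses translation invariance in all directions, which we lack in the index $k$. Instead we apply the $L^1$ contraction principle of Kru\v zkov \cite{Kru} to the gaps; this can be seen as a quantitative relative of the gap monotonicity of \cite{AH}. It shows that
\[
k\mapsto g(k)=\E(F_k-\tilde F_k)_+\quad\text{is convex, with }g(0)=0 .
\]
So $g\equiv 0$ as soon as $g(k)=o(k)$. Taking $\alpha=\kappa$, exact equality of the gaps is reduced to the weak law of large numbers $F_k/k\to\kappa$.

\subsubsection*{The law of large numbers}
Convexity for all $\alpha$ shows that $F_k/k$ has a limit $X$ in distribution. Since $g$ grows at most linearly, its second differences are summable. We use this to show that $F_k(x)/k$ is nearly constant on boxes $\{k\le K,\ |x|\le K^{1/2}\}$. If $X\le\alpha<\kappa$ with positive probability, then $(F_k-\tilde F_k)_+/k$ is small on most of such a box. Yet the first curve has curvature $\kappa$, so an excess force of about $(\kappa-\alpha)k$ must be transmitted through the box. An energy estimate of Caccioppoli type prevents this force from concentrating on a small set, which gives a contradiction.

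\subsection*{Organization of the paper}
Section~\ref{s.tools} collects basic estimates, and Section~\ref{s.coupling} introduces the coupling. The law of large numbers is proved in Section~\ref{s.lln}, Theorems~\ref{t.class} and \ref{t.extremal} in Section~\ref{s.class}, and Theorem~\ref{t.tail} in Section~\ref{s.tail}. Two proofs that go through a discretization are deferred to Appendix~\ref{app}.

\subsection*{Notation}
We write $\Delta a_k=a_{k+1}-2a_k+a_{k-1}$, and primes denote derivatives in $x$. We set $\log_+=\max(\log,0)$, and $O_P(1)$ denotes a tight family of random variables. The triangular probability density on $[-s,s]$ is $\phi_s(x)=s^{-2}(s-|x|)_+$, so that $\phi_s''=s^{-2}(\delta_{-s}-2\delta_0+\delta_s)$.

\section{Gibbs property, concentration \& log-concavity}\label{s.tools}

\subsection{Normalization}
Until the end of Section~\ref{s.lln} we take $t<\infty$. Put $L_k(x)=t^{1/3}\cL_k(x/(2t^{2/3}))$ and $\kappa=1/(2t)$. Assumption (i) says that $L$ has the Gibbs property with rate one bridges and $H(x)=e^x$, and that $L_1(x)+\kappa x^2/2$ is stationary. Let $\mathfrak G_\kappa$ be the set of laws of such ensembles, and let $\mathsf K_\kappa\in\mathfrak G_\kappa$ be the law obtained from $\h$. Throughout, the law $\mu$ of $L$ lies in $\mathfrak G_\kappa$. We write
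\[
u_k=L_{k+1}-L_k,\qquad F_k=e^{u_k},\qquad Y_k=F_k/k,\qquad S_k=L_1+\dots+L_k,\qquad F_0=0 .
\]
Let $\mathcal E_N$ be the $\sigma$-algebra generated by $L$ outside $\{1,\ldots,N\}\times(-N,N)$. The tail $\sigma$-algebra is $\cT=\bigcap_N\mathcal E_N$, and $\ET$ denotes conditional expectation given $\cT$.

Define the shifts $(\tau_yL)_k(x)=L_k(x+y)+\kappa xy+\kappa y^2/2$. They translate the gaps $u_k$, and they preserve $\cT$, the Gibbs property, and the law of $L_1$. By \cite[Theorem 1.1]{Dim}, two $e^x$-Brownian Gibbs ensembles whose first curves have the same law are equal in law. Hence $\mu$ is invariant under all $\tau_y$.

\subsection{The mean force}

The next lemma is an integration by parts formula in a form that needs no moments.

\begin{lemma}\label{l.shift}
Let $\psi_1,\psi_2,\ldots$ be compactly supported continuous functions, each smooth or piecewise linear, with only finitely many nonzero and with $|\psi_{j+1}-\psi_j|\le1$. Set
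\[
\mathcal M=\sum_{j\ge1}\Bigl(\int L_j\psi_j''-\int F_j(\psi_{j+1}-\psi_j)\Bigr),\qquad
\mathcal Q=\sum_{j\ge1}\int\Bigl((\psi_j')^2+F_j(\psi_{j+1}-\psi_j)^2\Bigr),
\]
where $\psi_j''$ is read as a measure. Then $\P(|\mathcal M|>\mathcal Q+r)\le2e^{-r}$ for all $r>0$.
\end{lemma}

\begin{proof}
Condition on $\mathcal E_N$ with $N$ large, and shift the underlying bridges by $\psi$. The Cameron--Martin formula gives
\[
\E\exp\Bigl(\sum_j\Bigl[\int L_j\psi_j''-\frac12\int(\psi_j')^2+\int F_j\bigl(1-e^{\psi_{j+1}-\psi_j}\bigr)\Bigr]\Bigr)=1 .
\]
Since $1-e^z\ge-z-z^2$ for $|z|\le1$, we get $\E e^{\mathcal M-\mathcal Q}\le1$. Now apply Markov's inequality to $\psi$ and to $-\psi$.
\end{proof}

For the KPZ line ensemble, the value of the mean in the following lemma was found in \cite{DS}.

\begin{lemma}\label{l.mean}
We have $\E F_k(0)=\kappa k$. Moreover, for every probability density $\phi\in C_c(\R)$, the average $R^{-1}\int\phi(x/R)F_k(x)\dif x$ converges to $\kappa k$ in $L^1$ as $R\to\infty$.
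\end{lemma}

\begin{proof}
Let $m_R=\int\phi_RF_k$ and $\hat S(x)=S_k(x)+k\kappa x^2/2$, so that $\hat S$ is stationary. For $R\geq 1$, apply Lemma~\ref{l.shift} with $\psi_j=R^{1/2}\phi_R\one_{j\le k}$. Then
\[
\mathcal M=R^{1/2}(m_R-\kappa k)+R^{-3/2}\bigl(\hat S(R)-2\hat S(0)+\hat S(-R)\bigr),\qquad \mathcal Q\le2kR^{-2}+m_R .
\]
Thus $R^{1/2}|m_R-\kappa k|\le m_R+O_P(1)$, and so $m_R\to\kappa k$ in probability. By the ergodic theorem for nonnegative processes, $m_R$ converges almost surely to the conditional expectation of $F_k(0)$ given the invariant $\sigma$-algebra. That conditional expectation therefore equals $\kappa k$. This gives the first claim, and the $L^1$ ergodic theorem gives the second.
\end{proof}

\subsection{Concentration given the tail}

The following consequence of the Brascamp--Lieb inequality is proved in Appendix~\ref{app}.

\begin{lemma}\label{l.BL}
Let $f:[0,\infty)\to\R$ be $1$-Lipschitz, let $\varphi$ be compactly supported and Riemann integrable, and let $J=\int\varphi f(Y_k)$. Then $\E|J-\ET J|\le(\kappa k^{-1}\int\varphi^2)^{1/2}$.
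\end{lemma}

\subsection{Deep gaps of the KPZ line ensemble}

The observation that the KPZ line ensemble is a log-concave perturbation of Brownian motion is due to Wu \cite{Wu}. We recall the argument in the form we need.

\begin{lemma}\label{l.logconcave}
Under $\mathsf K_\alpha$, the finite-dimensional distributions are log-concave. Moreover, $\Var(\sum_j\int g_j\dif L_j)\le\sum_j\int g_j^2$ for any finite family of compactly supported step functions $g_j$.
\end{lemma}

\begin{proof}
Both properties survive translations, the addition of deterministic functions, and limits in distribution. The law $\mathsf K_\alpha$ is obtained by these operations from the O'Connell--Yor ensembles \cite{CH16,Nica}. By \cite[Theorem 3.1 and Section 8]{OC}, the O'Connell--Yor ensemble with $n$ curves is in turn a limit, along a suitable sequence of starting points $z$, of diffusions in $\R^n$. On $[0,S]$, such a diffusion has density proportional to
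\[
\mathsf w(B(S))\exp\Bigl(-\sum_{i<n}\int_0^Se^{B_{i+1}-B_i}\Bigr)
\]
with respect to standard Brownian motion $B$ started from $z$, where $\mathsf w$ is the Whittaker function of index zero. (See also \cite[Appendices A.2 and A.3]{GH}.)

Givental's formula, recalled in \cite{OC}, writes $\mathsf w$ as a marginal of a log-concave function. So $\mathsf w$ is log-concave by Pr\'ekopa's theorem, and the displayed density is a log-concave functional of the path. Approximating the integral by Riemann sums and using Pr\'ekopa's theorem again, each finite-dimensional distribution is a Gaussian law reweighted by a log-concave function. Such a reweighting does not increase the variance of linear functionals \cite[Theorem 5.1]{BL}.
\end{proof}

We will use Borell's lemma \cite{Bor}: if $\zeta$ is a real log-concave variable and $\P(|\zeta|\le s)\ge2/3$, then $\P(|\zeta|>rs)\le Ce^{-cr}$ for all $r>0$, with absolute constants.

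\begin{lemma}\label{l.reference}
Under $\mathsf K_\alpha$, the quantity $\eps_k(\alpha):=\E|Y_k(0)-\alpha|+\E|\log(Y_k(0)/\alpha)|$ is finite and tends to $0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Finiteness follows from Lemmas~\ref{l.mean} and \ref{l.logconcave}. Let $\ell=k^{-1/4}$ and $\lambda=k^{-7/8}$, and take $\psi_j=\lambda\phi_\ell\one_{j\le k}$ in Lemma~\ref{l.shift}. Then $\E\mathcal Q$ is bounded in $k$, so
\[
\lambda\Bigl(\int S_k\phi_\ell''+\int F_k\phi_\ell\Bigr)=O_P(1).
\]
The variable $\lambda(\int S_k\phi_\ell''+\alpha k)$ has mean zero by stationarity, and variance at most $2\lambda^2k\ell^{-3}=2$ by Lemma~\ref{l.logconcave}. Since $\lambda k\to\infty$, it follows that
\[
Y_k(0)\int\phi_\ell(x)e^{u_k(x)-u_k(0)}\dif x=\int\phi_\ell Y_k\to\alpha\quad\text{in probability}.
\]
For $|x|\le\ell$, the increment $u_k(x)-u_k(0)$ is centered and log-concave, with variance at most $2\ell$. By Borell's lemma, the integral on the left tends to $1$ in $L^1$. Hence $\log(Y_k(0)/\alpha)\to0$ in probability. This variable is log-concave, so Borell's lemma gives convergence in $L^1$. Finally, $\E|Y_k(0)-\alpha|=2\E(\alpha-Y_k(0))_+\to0$ by Lemma~\ref{l.mean}.
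\end{proof}

\section{A stationary coupling}\label{s.coupling}

Given a second ensemble $\tilde L\sim\mathsf K_\alpha$, we mark its quantities with tildes and set
\[
V_k=(u_k-\tilde u_k)_+,\qquad G_k=(F_k-\tilde F_k)_+,\qquad W_k=V_1+\dots+V_k,\qquad G_0=W_0=0 .
\]
These are integrable under any coupling, since
\begin{equation}\label{e.dom}
V_k\le F_k+|\tilde u_k|\quad\text{and}\quad G_k\le F_k .
\end{equation}
The symbol $\cT$ always refers to the tail of $L$. The shifts act on $\tilde L$ with $\alpha$ in place of $\kappa$. The following proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{p.coupling}
Let $\mu\in\mathfrak G_\kappa$ and $\alpha>0$. There is a shift invariant coupling of $L\sim\mu$ and $\tilde L\sim\mathsf K_\alpha$ in which $\tilde L$ is independent of $\cT$ and the following hold.
\begin{enumerate}
\item[(a)] For $k\ge1$ and $0\le\varphi\in C_c^\infty(\R)$, almost surely $\ET\int(\varphi''V_k+\varphi\,\Delta G_k)\ge0$.
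\item[(b)] For integers $k,K\ge1$, the function $\rho_k=\min(W_k/K,1)$ is almost surely locally absolutely continuous, and
\[
\frac K4\,\E\int_0^1(\rho_k')^2\le\E\bigl[\rho_k(0)\bigl(G_{k+1}(0)-G_k(0)\bigr)\bigr].
\]
\end{enumerate}
\end{proposition}

Because $\tilde L$ is independent of $\cT$, Lemma~\ref{l.reference} gives the deterministic bound
\begin{equation}\label{e.approx}
\ET\bigl|k^{-1}G_k(x)-(Y_k(x)-\alpha)_+\bigr|+\ET\bigl|V_k(x)-\log_+(Y_k(x)/\alpha)\bigr|\le\eps_k(\alpha).
\end{equation}

\begin{lemma}\label{l.convex}
Let $g_\alpha(k)=\E G_k(0)$. Then $\Delta g_\alpha\ge0$, $\sum_{k\ge1}\Delta g_\alpha(k)\le\kappa$, and $g_\alpha(k)/k$ is nondecreasing. Moreover, $Y_k(0)$ converges in distribution to a random variable $X$ with values in $[0,\infty)$.
\end{lemma}

\begin{proof}
Take expectations in Proposition~\ref{p.coupling}(a). The term with $\varphi''$ vanishes by stationarity, so $\Delta g_\alpha\ge0$. Also $0\le g_\alpha(k)\le\kappa k$ for $k\geq 0$. Hence the increments of $g_\alpha$ are nondecreasing and lie in $[0,\kappa]$, which gives the claims about $g_\alpha$.

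By \eqref{e.approx}, $\E\min(Y_k(0),\alpha)=\kappa-g_\alpha(k)/k+o(1)$, and this converges for every $\alpha>0$. The variables $Y_k(0)$ are tight, and the law of a nonnegative variable $X$ is determined by the function $\alpha\mapsto\E\min(X,\alpha)$. So there is a unique limit law.
\end{proof}

\section{Law of large numbers for the deep gaps}\label{s.lln}

In this section we prove the following.

\begin{proposition}\label{p.lln}
For every $\mu\in\mathfrak G_\kappa$, we have $\E|Y_k(0)-\kappa|\to0$ as $k\to\infty$.
\end{proposition}

In the first two subsections we fix $0<\alpha<\beta$, allow constants to depend on $\alpha,\beta,\kappa$, and write
\[
h(y)=\min(\max(y,\alpha),\beta),\qquad q_k=\ET\, h(Y_k(0)).
\]

\subsection{Concentration at a point}

\begin{lemma}\label{l.point}
As $k\to\infty$, $\E|h(Y_k(0))-q_k|\to0$.
\end{lemma}

\begin{proof}
Let $\ell=k^{-2/3}$ and $\ell_0=k^{-5/6}$. By Lemma~\ref{l.BL}, the average $J=\ell_0^{-1}\int_0^{\ell_0}h(Y_k)$ satisfies $\E|J-\ET J|\to0$. So it suffices to prove that
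\begin{equation}\label{e.point}
\sup_{0\le y\le\ell_0}\E\bigl|h(Y_k(y))-h(Y_k(0))\bigr|\to0 .
\end{equation}

A hat will denote the affine function that agrees with a given function at $0$ and $\ell$. Fix $x\in(0,\ell)$ and $j\in\{k,k+1\}$. Let $\mathsf g_x$ be the Green function of $-\partial^2$ on $[0,\ell]$ with pole $x$ and zero boundary values, extended by zero. Apply Lemma~\ref{l.shift} with $\psi_j=\ell^{-1/2}\mathsf g_x$ and all other coordinates zero. We have
\[
0\le\psi_j\le\ell^{1/2},\qquad\int(\psi_j')^2\le1,\qquad\int L_j\psi_j''=\ell^{-1/2}\bigl(\hat L_j(x)-L_j(x)\bigr).
\]
The terms of $\mathcal M$ and $\mathcal Q$ that involve $F_{j-1}$ or $F_j$ have $L^1$ norm $O(k\ell^{3/2})=O(1)$. Therefore $u_k(x)-\hat u_k(x)=\ell^{1/2}O_P(1)$, uniformly in $x\in[0,\ell]$.

Let $m(x)=h(e^{\hat u_k(x)}/k)$. The map $u\mapsto h(e^u/k)$ is monotone, $\beta$-Lipschitz, and takes values in $[\alpha,\beta]$. In particular $m$ is monotone. By stationarity, the expectation in \eqref{e.point} equals
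\[
\frac2\ell\int_0^{\ell/2}\E\bigl|h(Y_k(x+y))-h(Y_k(x))\bigr|\dif x
=\frac2\ell\,\E\int_0^{\ell/2}|m(x+y)-m(x)|\dif x+o(1)\le\frac{2\beta\ell_0}\ell+o(1),
\]
which tends to zero.
\end{proof}

\subsection{Flatness on large boxes}

\begin{lemma}\label{l.flat}
For every $r\in\R$,
\[
\lim_{K\to\infty}\frac1{K^2}\sum_{j,k=1}^K\E\bigl|h(Y_j(0))-h(Y_k(r\sqrt K))\bigr|=0 .
\]
\end{lemma}

\begin{proof}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mu)$. The operators $U_xf=f\circ\tau_x$ form a strongly continuous group of isometries of $L^1(\mu)$ and of $L^2(\mu)$.

\smallskip
\emph{Step 1: an approximate equation.} Apply Proposition~\ref{p.coupling} once with $\alpha$ and once with $\beta$, and mark the two couplings by superscripts. Conditional expectations given $\cT$ are functions of $L$, so we may define
\[
a_k=\alpha+k^{-1}\ET G_k^\alpha(0)-k^{-1}\ET G_k^\beta(0),\qquad b_k=\log\alpha+\ET V_k^\alpha(0)-\ET V_k^\beta(0).
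\]
Note that $h(y)=\alpha+(y-\alpha)_+-(y-\beta)_+$ and $\log h(y)=\log\alpha+\log_+(y/\alpha)-\log_+(y/\beta)$. By \eqref{e.approx}, $a_k$ and $b_k$ are bounded in $L^\infty$ uniformly in $k$. By \eqref{e.approx} and Lemma~\ref{l.point},
\begin{equation}\label{e.ab}
\|a_k-q_k\|+\|b_k-\log q_k\|\to0 .
\end{equation}

For $s>0$ put $\mathsf A=s^{-1}\int_0^sU_x\dif x$ and $\mathsf D=s^{-1}(U_s-1)$. Then $\mathsf A^*\mathsf A=\int\phi_s(x)U_x\dif x$ and $-\mathsf D^*\mathsf D=s^{-2}(U_{-s}-2+U_s)$. Shift invariance of the coupling gives $\ET V_k(x)=U_x\ET V_k(0)$, and likewise for $G_k$. So Proposition~\ref{p.coupling}(a), applied to mollifications of $\phi_s$, shows that
\[
\mathsf A^*\mathsf A\,\Delta\ET G_k^\alpha(0)-\mathsf D^*\mathsf D\,\ET V_k^\alpha(0)\ge0 .
\]
The left side has mean $\Delta g_\alpha(k)$, which is therefore its $L^1$ norm. Subtracting the same expression for $\beta$, we get
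\begin{equation}\label{e.eq}
\bigl\|\mathsf A^*\mathsf A\,\Delta(ka_k)-\mathsf D^*\mathsf D\,b_k\bigr\|_{L^1}\le d_k:=\Delta g_\alpha(k)+\Delta g_\beta(k).
\end{equation}
By Lemma~\ref{l.convex}, $\sum_kd_k<\infty$.

\smallskip
\emph{Step 2: an energy inequality.} Let $z_k=\mathsf Aa_k$. Expanding the squares gives, for $k\ge2$,
\[
\Delta\bigl(k\|z_k\|^2\bigr)=2\langle z_k,\Delta(kz_k)\rangle+(k+1)\|z_{k+1}-z_k\|^2+(k-1)\|z_{k-1}-z_k\|^2 .
\]
We pair \eqref{e.eq} with the bounded function $a_k$. We then use \eqref{e.ab} and the inequality $(v-w)(\log v-\log w)\ge(v-w)^2/\beta$ for $v,w\in[\alpha,\beta]$. This gives
\[
\langle z_k,\Delta(kz_k)\rangle\ge\langle\mathsf Da_k,\mathsf Db_k\rangle-Cd_k\ge\beta^{-1}\|\mathsf Dq_k\|^2-s^{-2}e_k-Cd_k,
\]
where $e_k\to0$ and neither $e_k$ nor $C$ depends on $s$.

Now take $s=\sigma\sqrt K$ with $\sigma\in(0,1]$ fixed. For $0\le\omega\in C_c^\infty(0,\infty)$, set
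\[
\mathcal D_K=\sum_k\omega(k/K)\Bigl(k\|z_{k+1}-z_k\|^2+2\beta^{-1}\|\mathsf Dq_k\|^2\Bigr).
\]
The sum of $\omega(k/K)(s^{-2}e_k+Cd_k)$ over $k$ tends to $0$ as $K\to\infty$. Summing by parts, we obtain
\begin{equation}\label{e.energy}
\limsup_{K\to\infty}\mathcal D_K\le\limsup_{K\to\infty}\frac1K\sum_k\frac kK\,\omega''(k/K)\,\|z_k\|^2 .
\end{equation}

\smallskip
\emph{Step 3: two uses of \eqref{e.energy}.} The right side of \eqref{e.energy} is at most a constant $C_\omega$. Hence, for every compact $I\subset(0,\infty)$ and every $\sigma\in(0,1]$,
\[
\limsup_{K\to\infty}\frac1K\sum_{k/K\in I}\|U_{\sigma\sqrt K}q_k-q_k\|^2\le C_I\sigma^2 .
\]
By Jensen's inequality, $\|\mathsf Aq_k-q_k\|^2\le\int_0^1\|U_{v\sigma\sqrt K}q_k-q_k\|^2\dif v$. The reverse Fatou lemma and \eqref{e.ab} then give
\begin{equation}\label{e.zq}
\limsup_{K\to\infty}\frac1K\sum_{k/K\in I}\|z_k-q_k\|^2\le C_I\sigma^2 .
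\end{equation}
So we may replace $\|z_k\|^2$ by $\|q_k\|^2$ in \eqref{e.energy} at a cost of $C_\omega\sigma$. By Lemmas~\ref{l.convex} and \ref{l.point}, $\|q_k\|^2$ converges to $\E[h(X)^2]$. Also $\int y\,\omega''(y)\dif y=0$. Therefore \eqref{e.energy} improves to
\begin{equation}\label{e.small}
\limsup_{K\to\infty}\mathcal D_K\le C_\omega\sigma .
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Fix $\eta\in(0,1)$, choose $\omega\ge\one_{[\eta,1]}$, and restrict $j$ and $k$ to $[\eta K,K]$. By the Cauchy--Schwarz inequality, $\|z_j-z_k\|^2\le C_\eta\mathcal D_K$. Combining this with \eqref{e.zq} and \eqref{e.small}, and letting $\sigma\to0$ after $K\to\infty$, we get $K^{-2}\sum_{j,k}\|q_j-q_k\|^2\to0$.

For $r\ne0$, take $\sigma=|r|/n$ with $n$ a large integer. By the triangle inequality and \eqref{e.small},
\[
\limsup_{K\to\infty}\frac1K\sum_k\|U_{r\sqrt K}q_k-q_k\|^2\le n^2\sigma^2\limsup_{K\to\infty}\sum_k\|\mathsf Dq_k\|^2\le C_\omega r^2\sigma,
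\]
and we let $n\to\infty$. Lemma~\ref{l.point} allows us to replace $q_j$ by $h(Y_j(0))$ and $U_{r\sqrt K}q_k$ by $h(Y_k(r\sqrt K))$. The indices below $\eta K$ contribute at most $2\beta\eta$ to the average in the statement, and $\eta$ is arbitrary.
\end{proof}

\subsection{Identifying the limit}

\begin{proof}[Proof of Proposition~\ref{p.lln}]
Since $\E|Y_k(0)-\kappa|=2\E(\kappa-Y_k(0))_+$, it suffices to show that $X\ge\kappa$ almost surely. Suppose instead that $p=\P(X\le\alpha)>0$ for some $\alpha\in(0,\kappa)$. We use the coupling of Proposition~\ref{p.coupling} with this $\alpha$.

\smallskip
\emph{Step 1: boxes on which $W_K$ is small.} Let
\[
\Xi_K=\frac1{2K}\int_{-1}^1W_K(r\sqrt K)\dif r .
\]
For any $\beta>\alpha$ we have $\log_+(y/\alpha)=\log(h(y)/\alpha)+\log_+(y/\beta)$, and $\E\log_+(Y_k(x)/\beta)\le\kappa/\beta$. We use \eqref{e.approx}, Lemma~\ref{l.flat} and bounded convergence in $r$, and then let $\beta\to\infty$. This yields
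\[
\frac1K\sum_{j\le K}\E\bigl|\Xi_K-\log_+(Y_j(0)/\alpha)\bigr|\to0 .
\]
Hence $\Xi_K\to\log_+(X/\alpha)$ in distribution. By \eqref{e.approx} and Lemma~\ref{l.BL}, $\E|\Xi_K-\ET\Xi_K|\to0$, so $\ET\Xi_K$ has the same limit. The limit has an atom of mass $p$ at zero. Thus there are $\eta_K\to0$ such that the events
\[
A_K=\{\ET\Xi_K\le\eta_K\}\in\cT
\]
have probability at least $p/2$ for all large $K$. Note that $\E[\Xi_K\one_{A_K}]\le\eta_K$.

Fix a probability density $\phi\in C_c^\infty(-1,1)$, and set
\[
\varphi(x)=K^{-1/2}\phi(x/\sqrt K),\qquad\bar G_k=\int\varphi G_k,\qquad\Theta_K=K^{-2}\sum_{k\le K/2}\bar G_k .
\]

\smallskip
\emph{Step 2: $\Theta_K$ is bounded below on $A_K$.} Sum Proposition~\ref{p.coupling}(a) over the indices $1,\ldots,k$. For $k\le K$ this gives
\[
\ET\bigl[\bar G_{k+1}-\bar G_k-\bar G_1\bigr]\ge-\ET\int\varphi''W_k\ge-2\|\phi''\|_\infty\ET\Xi_K .
\]
So $\ET\bar G_k\ge k(\ET\bar G_1-C\eta_K)$ on $A_K$. Next, $\bar G_1\ge\int\varphi(F_1-\tilde F_1)$, which tends to $\kappa-\alpha$ in $L^1$ by Lemma~\ref{l.mean}. Finally, $\E|\Theta_K-\ET\Theta_K|\to0$ by \eqref{e.approx} and Lemma~\ref{l.BL}. Since $K^{-2}\sum_{k\le K/2}k\to1/8$, we conclude that
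\begin{equation}\label{e.lower}
\P\bigl(\Theta_K\ge(\kappa-\alpha)/9\ \big|\ A_K\bigr)\to1 .
\end{equation}

\smallskip
\emph{Step 3: $\Theta_K$ is small on $A_K$.} Sum Proposition~\ref{p.coupling}(b) over $k\le K$, and sum by parts using $\rho_0=0$. We get
\begin{equation}\label{e.cacc}
\frac K4\sum_{k\le K}\E\int_0^1(\rho_k')^2+\sum_{k\le K}\E\bigl[G_k(0)(\rho_k(0)-\rho_{k-1}(0))\bigr]\le\E\bigl[\rho_K(0)G_{K+1}(0)\bigr]\le2\kappa K .
\end{equation}
All terms on the left are nonnegative. So there is a deterministic $k_*\in[K/2,K]$ for which $\varrho(r)=\rho_{k_*}(r\sqrt K)$ satisfies $\E\int_{-1}^1(\varrho')^2\le32\kappa$. Also $\int_{-1}^1\varrho\le2\Xi_K$.

Let $M\geq 1$. If $\int_{-1}^1(\varrho')^2\le M$ and $\varrho$ takes the value $1$ in $[-1,1]$, then $\varrho\ge1/2$ on a subinterval of length $1/(4M)$, so $\Xi_K\geq 1/(16M)$. By Markov's inequality, letting $K\to\infty$ and then $M\to\infty$, the event
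\[
B_K=\Bigl\{\sup_{|x|\le\sqrt K}W_{k_*}(x)<K\Bigr\}
\]
satisfies $\P(B_K\mid A_K)\to1$.

On $B_K$ we have $\rho_k-\rho_{k-1}=V_k/K$ on the support of $\varphi$, for all $k\le K/2$. So \eqref{e.cacc} and stationarity give
\[
\E\Bigl[\one_{B_K}K^{-2}\sum_{k\le K/2}\int\varphi\,G_kV_k\Bigr]\le2\kappa .
\]
Now $G_k=\tilde F_k(e^{V_k}-1)$. Separating the cases $V_k>M$ and $V_k\le M$, we have
\[
G_k\le M^{-1}G_kV_k+e^M\bigl(\alpha kV_k+|\tilde F_k-\alpha k|\bigr).
\]
It follows that
\[
\E\bigl[\Theta_K\one_{A_K\cap B_K}\bigr]\le\frac{2\kappa}M+Ce^M\Bigl(\eta_K+K^{-2}\sum_{k\le K}k\,\eps_k(\alpha)\Bigr).
\]
Letting $K\to\infty$ and then $M\to\infty$ shows that the left side tends to $0$. This contradicts \eqref{e.lower}, because $\P(A_K)\ge p/2$ and $\P(B_K\mid A_K)\to1$.
\end{proof}

\section{Stationary and extremal ensembles}\label{s.class}

\begin{proof}[Proof of Theorem~\ref{t.class}]
First let $t<\infty$, and use Proposition~\ref{p.coupling} with $\alpha=\kappa$. By Proposition~\ref{p.lln} and Lemma~\ref{l.reference}, $g_\kappa(k)/k\to0$. This sequence is nonnegative and nondecreasing by Lemma~\ref{l.convex}, so it vanishes identically. Thus $F_k(0)\le\tilde F_k(0)$ almost surely, and equality holds because the means agree. By stationarity and continuity, $u_k\equiv\tilde u_k$ for all $k$. Hence $w=L_k-\tilde L_k$ does not depend on $k$.

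Fix $\phi\in C_c^\infty(\R)$, and apply Lemma~\ref{l.shift} to both ensembles with $\psi_j=K^{-1/2}\phi\one_{j\le K}$ and $K$ large. Then $\E\mathcal Q=\int(\phi')^2+\kappa\int\phi^2$ for both, so
\[
K^{1/2}\int w\phi''=\mathcal M-\tilde{\mathcal M}=O_P(1)\quad\text{as }K\to\infty .
\]
Therefore $\int w\phi''=0$ almost surely. Using a countable dense family of $\phi$, we see that $w$ is affine. The family $(w(x))_{x\in\R}$ is tight, since $w$ is a difference of two stationary processes. So $w$ is a random constant.

The process $\tilde L_1(x)+\kappa x^2/2$ is ergodic, and it is integrable by Lemma~\ref{l.logconcave}. Hence, almost surely,
\[
w=\lim_{R\to\infty}\frac1R\int_0^R\bigl(L_1(x)+\kappa x^2/2\bigr)\dif x-\E\tilde L_1(0).
\]
The right side is $\cT$-measurable, so $w$ is independent of $\tilde L=L-w$. Undoing the scaling gives the theorem, with $\xi=t^{-1/3}w$.

For $t=\infty$, the main theorem of \cite{AH} says that a Brownian Gibbs ensemble for which $(\cL_1(x)+x^2)_{x\in\R}$ is tight has the law of $\mathfrak h^\infty$ plus an independent random affine function. Tightness forces the slope to vanish, and ergodicity identifies the constant as \eqref{e.level}.
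\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.extremal}]
Run the previous proof with $\mu=\mathsf K_\kappa$. Then $w=0$, so $L=\tilde L$ is independent of its own tail, and $\cT$ is trivial. If $B$ is an event depending on finitely many curves on a bounded interval, then $\tau_y^{-1}B\in\mathcal E_N$ for all large $|y|$. For any event $A$, backward martingale convergence gives $\P(A\mid\mathcal E_N)\to\P(A)$ in $L^1$. These two facts imply mixing.

A Gibbs measure is extremal exactly when its tail is trivial \cite[Theorem 2.1]{Pre}. So each $\h+c$ is extremal. Conversely, if $\cL$ is extremal and satisfies (i), then the tail-measurable variable $\xi$ is constant.
\end{proof}

\section{One-point estimates}\label{s.tail}

\subsection{The KPZ line ensemble}

Let $\bar F_t(\theta)=\P(\h_1(0)\ge\theta)$, and let $f_t$ be the density of $\h_1(0)$.

\begin{proposition}\label{p.kpz}
The functions $\bar F_t$ and $f_t$ are log-concave. For each $t_0>0$, uniformly over $t\in[t_0,\infty]$ as $\theta\to\infty$,
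\[
\bar F_t(\theta)=\Pi_t(\theta)\bigl(1+O(\theta^{-1/2}\log^2\theta)\bigr),\qquad f_t(\theta)=2\theta^{1/2}\Pi_t(\theta)\bigl(1+O(\theta^{-1/2}\log^2\theta)\bigr).
\]
\end{proposition}

We first list the inputs. Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy point process, and let $\gamma=t^{1/3}<\infty$. The formula of \cite{ACQ}, as stated in \cite[Theorem 2.1]{BG}, reads
\[
\E\exp\bigl(-ve^{\gamma\h_1(0)}\bigr)=\E\prod_{k\geq 1}\bigl(1+ve^{\gamma\mathfrak a_k}\bigr)^{-1},\qquad v\ge0 .
\]
As observed in \cite{GS}, this means that
\begin{equation}\label{e.GS}
\h_1(0)\overset d=\zeta_\gamma:=\gamma^{-1}\log\sum_{k\geq 1}E_ke^{\gamma\mathfrak a_k},
\end{equation}
where the $E_k$ are independent mean one exponential variables, independent of the points. Since $\E Z(s,0)=(2\pi s)^{-1/2}$, comparing first moments gives
\begin{equation}\label{e.first}
\E\sum_ke^{\gamma\mathfrak a_k}=(4\pi\gamma^3)^{-1/2}e^{\gamma^3/12},\qquad\gamma>0 .
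\end{equation}
The Airy point process is determinantal with a positive semidefinite kernel. By Hadamard's inequality, its correlation functions are bounded by products of the intensity $\mathrm{Ai}'(x)^2-x\mathrm{Ai}(x)^2$. By the asymptotics of the Airy function, the mean number of points above $s$ is $\nu(s)=\Pi_\infty(s)(1+O(s^{-3/2}))$. The Bonferroni inequalities then give
\begin{equation}\label{e.TW}
\P(\mathfrak a_1\geq s)=\Pi_\infty(s)\bigl(1+O(s^{-3/2})\bigr),\qquad\P(\mathfrak a_2>s)\le\nu(s)^2 .
\end{equation}
Finally, the logarithmic derivative of $\Gamma$ at $1+p$ is $O(\log(2+p))$ for $p\ge0$. So, for $t\ge t_0$ and $|y|\le\theta/2$,
\begin{equation}\label{e.Pi}
\log\Pi_t(\theta-y)-\log\Pi_t(\theta)=2\theta^{1/2}y+O\bigl(\theta^{-1/2}(y^2+|y|\log\theta)\bigr).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p.kpz}]
The law of $\h_1(0)$ is log-concave by Lemma~\ref{l.logconcave} when $t<\infty$. The same holds for $t=\infty$, since $\zeta_\gamma\to\mathfrak a_1$ as $\gamma\to\infty$. Hence $f_t$ and $\bar F_t$ are log-concave. The tail estimate for $t=\infty$ is \eqref{e.TW}, so in the first two steps we take $\gamma_0:=t_0^{1/3}\le\gamma<\infty$.

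\smallskip
\emph{Step 1: the first term of \eqref{e.GS}.} Let $b=\mathfrak a_1+\gamma^{-1}\log E_1$ and $p=2\theta^{1/2}/\gamma$. On the event $\{\theta^{-2}\le E_1\le\theta^2\}$, \eqref{e.TW} and \eqref{e.Pi} give
\[
\P(b\ge\theta\mid E_1)=\Pi_\infty(\theta)\,E_1^p\,\bigl(1+O(\theta^{-1/2}\log^2\theta)\bigr).
\]
The event $\{E_1<\theta^{-2}\}$ contributes $O(\theta^{-2}\Pi_\infty(\theta))$ to $\P(b\ge\theta)$, and at most $\theta^{-2}$ to $\E E_1^p$. The event $\{E_1>\theta^2\}$ contributes at most $e^{-\theta^2}$ and $\Gamma(1+2p)^{1/2}e^{-\theta^2/2}$, respectively. Since $p=O(\theta^{1/2})$ and $\E E_1^p=\Gamma(1+p)\ge1/2$, we obtain
\begin{equation}\label{e.b}
\P(b\ge\theta)=\Pi_t(\theta)\bigl(1+O(\theta^{-1/2}\log^2\theta)\bigr).
\end{equation}

\smallskip
\emph{Step 2: the remaining terms.} Let $\gamma_1=\gamma_0/20$. We bound the moments of $e^{\gamma_1\zeta_{\gamma_1}}$ using Minkowski's inequality given the points, then the bound on correlation functions, and then \eqref{e.first}. With $\mathcal P$ running over the set partitions of $\{1,\ldots,n\}$, this gives
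\[
\E e^{n\gamma_1\zeta_{\gamma_1}}\le n!\,\E\Bigl(\sum_ke^{\gamma_1\mathfrak a_k}\Bigr)^n\le n!\sum_{\mathcal P}\prod_{B\in\mathcal P}\E\sum_ke^{|B|\gamma_1\mathfrak a_k}\le(Cn^2)^ne^{\gamma_1^3n^3/12}.
\]
Markov's inequality with $n=\lceil2s^{1/2}/\gamma_1\rceil$ yields $\P(\zeta_{\gamma_1}>s)\le e^{-s^{3/2}}$ for large $s$. Note that $\frac83(0.8)^{3/2}>1.9$. So, by \eqref{e.TW}, the event $\{\mathfrak a_2\le0.8\,\theta,\ \zeta_{\gamma_1}\le2\theta\}$ fails with probability at most $e^{-1.9\,\theta^{3/2}}$ for large $\theta$. On this event,
\[
\sum_{k\ge2}E_ke^{\gamma\mathfrak a_k}\le e^{(\gamma-\gamma_1)\mathfrak a_2+\gamma_1\zeta_{\gamma_1}}\le e^{0.9\,\gamma\theta},
\]
and so $\zeta_\gamma\ge\theta$ implies $b\ge\theta-\theta^{-1}$ once $\theta$ is large in terms of $\gamma_0$. Thus
\[
\P(b\ge\theta)\le\bar F_t(\theta)\le\P(b\ge\theta-\theta^{-1})+e^{-1.9\,\theta^{3/2}} .
\]
The tail estimate now follows from \eqref{e.b} and \eqref{e.Pi}.

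\smallskip
\emph{Step 3: the density.} The function $\Lambda=-\log\bar F_t$ is convex, so
\[
\Lambda(\theta)-\Lambda(\theta-1)\le f_t(\theta)/\bar F_t(\theta)\le\Lambda(\theta+1)-\Lambda(\theta).
\]
By the tail estimate and \eqref{e.Pi}, both bounds equal $2\theta^{1/2}+O(\theta^{-1/2}\log^2\theta)$.
\end{proof}

\subsection{Control on the level}

\begin{lemma}\label{l.BK}
If $\cL$ satisfies {\rm(i)} and {\rm(BK)}, then there is $C$ such that $\log\E e^{\lambda\xi}\le\lambda(\log\lambda)^C$ for all large $\lambda$.
\end{lemma}

\begin{proof}
Write $\cL=\h+\xi$ as in Theorem~\ref{t.class}. Choose $m$ with $\P(\h_2(0)\ge-m)\ge3/4$, and let $s=(\log\theta)^C+m$ with $C$ from (BK). For every $x$,
\[
\P\bigl(\xi>s,\ \h_2(x)+x^2\ge-m\ \big|\ \cL_1(0)\ge\theta\bigr)\le\tfrac12 .
\]
The process $\h_2(x)+x^2$ is ergodic, by Theorem~\ref{t.extremal} for $t<\infty$ and by \cite{CS} for $t=\infty$. Averaging over $x\in[0,R]$ and letting $R\to\infty$ therefore gives $\P(\xi>s\mid\cL_1(0)\ge\theta)\le2/3$. By independence of $\xi$ and $\h$,
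\[
\P(\xi\ge s+1)\,\bar F_t(\theta-s-1)\le\P(\cL_1(0)\ge\theta)\le3\,\P(\cL_1(0)\ge\theta,\ \xi\le s)\le3\bar F_t(\theta-s).
\]
Proposition~\ref{p.kpz} and \eqref{e.Pi} now give $\P(\xi\ge s+1)\le e^{-\theta^{1/2}}$ for large $\theta$. Hence $\P(\xi\ge r)\le\exp(-e^{r^c})$ for some $c>0$ and all large $r$. Integrating this bound against $\lambda e^{\lambda r}$ proves the lemma.
\end{proof}

\subsection{General ensembles}

\begin{proof}[Proof of Theorem~\ref{t.tail}]
By Theorem~\ref{t.class}, the tail and the density of $\cL_1(0)$ at $\theta$ equal $\E g(\theta-\xi)$, with $g=\bar F_t$ and $g=f_t$ respectively. Put $\lambda=2\theta^{1/2}$ and
\[
r=\log\theta+\tfrac13\theta^{-1/2}\log_+\E e^{3\theta^{1/2}\xi}.
\]
Under \eqref{e.cubic}, $\E\exp(A\xi_+^3)<\infty$ for every $A>0$. Since $3\theta^{1/2}\xi\le A\xi_+^3+CA^{-1/2}\theta^{3/4}$, it follows that $r=o(\theta^{1/4})$. By Proposition~\ref{p.kpz} and \eqref{e.Pi},
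\[
g(\theta-y)=g(\theta)\,e^{\lambda y}\bigl(1+O(\theta^{-1/2}r^2)\bigr)\quad\text{for }|y|\le5r .
\]
We use this at $y=\pm1$, together with the concavity of $\log g$. For large $\theta$, it shows that $g(\theta-y)/g(\theta)$ is at most $e^{(\lambda+1)y}$ for all $y\ge1$, and at most $e^{(\lambda-1)y}$ for all $y\le-1$. So the event $\{|\xi|>5r\}$ contributes at most
\[
e^{-5r(\theta^{1/2}-1)}\,\E e^{3\theta^{1/2}\xi}+e^{-5r(\lambda-1)}\le2e^{-r\theta^{1/2}}
\]
to each of $\E g(\theta-\xi)/g(\theta)$ and $\E e^{\lambda\xi}$. Since $\xi$ is finite, $\E e^{\lambda\xi}\ge e^{-C\theta^{1/2}}$. As $r\ge\log\theta$, these contributions are negligible, and
\[
\E g(\theta-\xi)=g(\theta)\,\E\bigl[e^{\lambda\xi}\bigr]\bigl(1+O(\theta^{-1/2}r^2)\bigr).
\]
Together with Proposition~\ref{p.kpz}, this proves both asymptotic formulas.

In case (a), $\xi$ is constant, because it is a shift invariant and tail-measurable function of $\cL_1$. So \eqref{e.cubic} holds and $r=O(\log\theta)$. The uniformity for $\cL=\h$ is part of Proposition~\ref{p.kpz}. In case (b), Lemma~\ref{l.BK} and Markov's inequality give \eqref{e.cubic}. The same lemma gives $r\le(\log\theta)^C$ and, with the lower bound on $\E e^{\lambda\xi}$ above, the stated bound on its logarithm.
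\end{proof}

\appendix

\section{Concentration \& coupling proofs}\label{app}

\subsection{The discretized Gibbs measure}

Fix $N\in\mathbb N$. The \emph{boundary data} consist of the values $L_k(\pm N)$ for $k\le N$ and the curve $L_{N+1}$ on $[-N,N]$. For $\delta=2^{-m}$, let $\mathbb X=\delta\Z\cap(-N,N)$ and
\[
\mathcal U_\delta=\sum_{k=1}^N\Bigl(\frac1{2\delta}\sum_{x\in\mathbb X\cup\{-N\}}\bigl(L_k(x+\delta)-L_k(x)\bigr)^2+\delta\sum_{x\in\mathbb X}F_k(x)\Bigr).
\]
This is a smooth, strongly convex function of the variables $L_k(x)$, $k\le N$, $x\in\mathbb X$. Let $\P_\delta$ be the law with density proportional to $e^{-\mathcal U_\delta}$, viewed as a law on curves by linear interpolation.

Equivalently, $\P_\delta$ is the law of interpolated Brownian bridges reweighted by $\exp(-\delta\sum_{k,x}F_k(x))$. This weight lies in $(0,1]$ and converges pathwise to the Gibbs weight. So $\P_\delta$ converges weakly, as $\delta\to0$, to the conditional law given $\mathcal E_N$. The mean of the weight is bounded below, uniformly in $\delta$ and over bounded sets of boundary data. Hence all exponential moments of $\max_{k\le N}\sup_{[-N,N]}|L_k|$ under $\P_\delta$ are bounded, with the same uniformity. This supplies the uniform integrability for the limits $\delta\to0$ below.

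\subsection{Proof of Lemma~\ref{l.BL}}

Take $N>k$ with $\varphi$ supported in $(-N,N)$. Let $J_\delta=\delta\sum_x\varphi(x)f(Y_k(x))$. Consider a direction $\psi=(\psi_j(x))$, and write $v=\psi_{k+1}-\psi_k$. Then $\mathrm{Hess}\,\mathcal U_\delta(\psi,\psi)\ge\delta\sum_xF_kv^2$. By the Cauchy--Schwarz inequality, at almost every point,
\[
(\nabla J_\delta\cdot\psi)^2\le\Bigl(\frac\delta k\sum_x|\varphi|F_k|v|\Bigr)^2\le\Bigl(\frac\delta{k^2}\sum_x\varphi^2F_k\Bigr)\,\mathrm{Hess}\,\mathcal U_\delta(\psi,\psi).
\]
The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} bounds the variance of $J_\delta$ under $\P_\delta$ by the mean of $\nabla J_\delta\cdot(\mathrm{Hess}\,\mathcal U_\delta)^{-1}\nabla J_\delta$. This is at most the mean of $k^{-2}\delta\sum_x\varphi^2F_k$. Letting $\delta\to0$ gives
\[
\Var(J\mid\mathcal E_N)\le k^{-2}\,\E\Bigl[\int\varphi^2F_k\ \Big|\ \mathcal E_N\Bigr].
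\]
By Lemma~\ref{l.mean}, $\E|J-\E[J\mid\mathcal E_N]|\le(\kappa k^{-1}\int\varphi^2)^{1/2}$. Since $J$ is integrable, $\E[J\mid\mathcal E_N]\to\ET J$ in $L^1$ as $N\to\infty$. \qed

\subsection{Proof of Proposition~\ref{p.coupling}}

For $K\geq1$, let $\Psi$ be the convex function on $[0,\infty)$ with $\Psi(0)=0$ and $\Psi'(w)=\min(w/K,1)$, so that $\rho_k=\Psi'(W_k)$. Since $0\le\Psi''\le1/K$,
\begin{equation}\label{e.bregman}
\Psi(v)-\Psi(w)-\Psi'(w)(v-w)\ge\tfrac K2\bigl(\Psi'(v)-\Psi'(w)\bigr)^2 .
\end{equation}
For $\eta=2^{-n}$, let $D_\eta(\rho)=\eta^{-1}\sum_{x\in\eta\Z\cap[0,1)}(\rho(x+\eta)-\rho(x))^2$. For continuous $\rho$, this increases to $\int_0^1(\rho')^2$ as $\eta\downarrow0$, and the limit is infinite unless $\rho$ is absolutely continuous on $[0,1]$.

We consider the following functionals of the pair $(L,\tilde L)$, with $0\le\varphi\in C_c^\infty(\R)$:
\begin{align*}
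I&=\int\bigl(\varphi''V_k+\varphi\,\Delta G_k\bigr),\qquad\text{or}\\
I&=\int\bigl(\varphi''\Psi(W_k)+\varphi\rho_k(G_{k+1}-G_k)\bigr)-\frac K2D_\eta(\rho_k),\quad\text{where }\varphi\ge\one_{[0,1]} .
\end{align*}
Each is continuous. By \eqref{e.dom}, each satisfies $|I|\le I_1(L)+I_2(\tilde L)$ with $I_1$ and $I_2$ integrable. We will construct a shift invariant coupling, with $\tilde L$ independent of $\cT$, such that
\begin{equation}\label{e.goal}
\E[\chi I]\ge0
\end{equation}
for all these $I$ and all bounded, nonnegative, $\cT$-measurable $\chi$.

This suffices. The first kind of $I$ gives (a). For (b), take the second kind with $\int\varphi=2$ and $\chi=1$. The term with $\varphi''$ has mean zero by stationarity, and we let $\eta\downarrow0$.

\smallskip
\emph{Step 1: the dynamics.} Sample $L$ and $\tilde L$ independently, fix $N$, and keep both ensembles outside $\{1,\ldots,N\}\times(-N,N)$. Inside, start from conditionally independent samples of the two measures $\P_\delta$. Run the equations
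\[
\mathrm dL_k(x)=\bigl(\partial_\delta^2L_k(x)+F_k(x)-F_{k-1}(x)\bigr)\dif s+(2/\delta)^{1/2}\dif B_{k,x}(s),\qquad k\le N,\ x\in\mathbb X,
\]
for both ensembles, with the same independent Brownian motions $B_{k,x}$. Here $\partial_\delta^2f(x)=\delta^{-2}(f(x+\delta)-2f(x)+f(x-\delta))$. The drift is $-\delta^{-1}\nabla\mathcal U_\delta$. So each system has a global strong solution and preserves its own measure $\P_\delta$.

The noise cancels in the difference. For $k<N$,
\[
\partial_s(u_k-\tilde u_k)=\partial_\delta^2(u_k-\tilde u_k)+\Delta(F_k-\tilde F_k).
\]
We claim that, for almost every $s$,
\begin{equation}\label{e.kato}
\partial_sV_k\le\partial_\delta^2V_k+\Delta G_k .
\end{equation}
The point is that $u_k-\tilde u_k$ and $F_k-\tilde F_k$ have the same sign. Where they are positive, taking positive parts leaves the diagonal terms unchanged and can only increase the others. Elsewhere the left side of \eqref{e.kato} vanishes for almost every $s$, and the right side is nonnegative.

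Summing \eqref{e.kato} over the indices $1,\ldots,k$ and dropping the term $-G_1$ gives $\partial_sW_k\le\partial_\delta^2W_k+G_{k+1}-G_k$. We multiply by $\rho_k\ge0$ and use \eqref{e.bregman} to get
\begin{equation}\label{e.kato2}
\partial_s\Psi(W_k)\le\partial_\delta^2\Psi(W_k)-\frac K{2\delta^2}\bigl(\rho_k(\cdot+\delta)-\rho_k\bigr)^2+\rho_k(G_{k+1}-G_k).
\end{equation}

\smallskip
\emph{Step 2: a coupling in a box.} Let $\mathbb Q_{N,\delta}$ be the law of the pair at an independent uniform time in $[0,\delta^{-1}]$. Given both exteriors, the interior of $\tilde L$ has a law that depends only on its own exterior. So $\tilde L$ is independent of $\mathcal E_N$ under $\mathbb Q_{N,\delta}$. The marginals converge to $\mu$ and $\mathsf K_\alpha$ as $\delta\to0$. Let $\mathbb Q_N$ be a subsequential limit. It is a coupling of $\mu$ and $\mathsf K_\alpha$ in which $\tilde L$ is independent of $\mathcal E_N$.

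Consider a functional $I$ with $k<N$ and $\varphi$ supported in $(-N,N)$. Multiply \eqref{e.kato} or \eqref{e.kato2} by $\delta\varphi(x)$, sum by parts in $x$, and average over $s\in[0,\delta^{-1}]$. In the second case we also use $D_\delta\ge D_\eta$ for $\delta\le\eta$. Since $V_k$ and $\Psi(W_k)$ are nonnegative, the time average of the left side is at least $-\delta$ times the initial value of $\delta\sum_x\varphi V_k$ or $\delta\sum_x\varphi\Psi(W_k)$. Hence the Riemann sum version of $I$ has conditional mean at least $-C\delta$ given both exteriors, with $C$ uniform over bounded sets of boundary data.

Multiply this inequality by a bounded continuous function $\chi\ge0$ of the exterior of $L$, and by a continuous cutoff that vanishes when either set of boundary data is large. The Riemann sums converge to $I$ uniformly on compact sets of paths, so we may let $\delta\to0$. Since $I$ is integrable under $\mathbb Q_N$, we may then remove the cutoff and pass from continuous to measurable $\chi$. Thus \eqref{e.goal} holds under $\mathbb Q_N$ for all bounded $\mathcal E_N$-measurable $\chi\ge0$, and in particular for $\cT$-measurable ones.

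\smallskip
\emph{Step 3: the stationary limit.} Let $\bar{\mathbb Q}_N$ be the average of the shifts of $\mathbb Q_N$ by $y\in[-N/2,N/2]$. The shifts preserve both marginals and $\cT$. So $\bar{\mathbb Q}_N$ is a coupling in which $\tilde L$ is independent of $\cT$. Step 2 applies equally to translates of $I$: for the term $D_\eta$, it applies directly to dyadic translates and then, by continuity, to all of them. Hence, for each fixed $I$, \eqref{e.goal} holds under $\bar{\mathbb Q}_N$ when $N$ is large.

Let $\mathbb Q$ be a subsequential limit of $\bar{\mathbb Q}_N$. It is shift invariant, because a fixed shift changes $\bar{\mathbb Q}_N$ by $O(1/N)$ in total variation. Any bounded measurable $\chi(L)$ can be approximated in $L^1(\mu)$ by uniformly bounded continuous functions. The marginals do not depend on $N$, and $|I|\le I_1(L)+I_2(\tilde L)$, so the resulting error in $\E[\chi I]$ is small uniformly in $N$. Therefore \eqref{e.goal} passes to $\mathbb Q$. In the same way, the identity $\E[\chi\,g(\tilde L)]=\E[\chi]\,\E[g(\tilde L)]$ passes to $\mathbb Q$ for bounded continuous $g$ and bounded $\cT$-measurable $\chi$. So $\tilde L$ is independent of $\cT$ under $\mathbb Q$. \qed

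\end{document}
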